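# The Tracy–Widom β law satisfies an algebraic differential equation if and only if β is rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Tracy–Widom β distribution function satisfies an algebraic differential equation exactly when β is rational. For rational β the equation comes from a finite Riemann–Hilbert problem for the β-ensemble. For irrational β no Painlevé formula of any order exists. We also prove that the law of the largest real eigenvalue of the real Ginibre ensemble satisfies no algebraic differential equation.

## 1. Introduction

Bothner [Bo] starts from the observation that the edge laws of the Gaussian orthogonal and real Ginibre ensembles have the same form,
$$\exp\Big[-\tfrac12\int_t^\infty (s-t)p(s)^2\,ds-\tfrac12\int_t^\infty p(s)\,ds\Big].\tag{1}$$
In the first case $p$ solves Painlevé II. In the second, $p$ is described by a Riemann–Hilbert problem. He explains (1) through Hankel composition operators and notes that the resulting chain of differential relations seemingly does not close in general. This leaves the question of which edge laws obey an ordinary differential equation at all. We answer it for the whole Tracy–Widom family $F_\beta$, $\beta>0$, and for the real Ginibre law.

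An *algebraic differential equation* (ADE) is an equation $P(x,u,u',\dots,u^{(r)})=0$ with $P$ a nonzero complex polynomial. The analytic solutions of ADEs include all Painlevé transcendents and their higher-order analogues. They are closed under algebraic operations, composition, differentiation and integration.

**Previous results.** Tracy and Widom [TW] found Painlevé formulas for $\beta=1,2,4$. Ramírez, Rider and Virág [RRV] constructed $F_\beta$ for all β and asked for analogous formulas. Bloemendal and Virág [BV] showed that $F_\beta(x)=F(x,+\infty)$, where the edge law $F(x,w)$ of the rank-one spiked ensemble solves a linear PDE. They related this PDE to a Lax pair for $\beta=2,4$ and asked about other values.

Rumanov [Ru1] constructed Lax pairs for the PDE at even β and suggested that classical integrability extends to all β. He derived a formula for $F_6$ [Ru2], which was partly justified in [GIKM]. Deift [De, Problem 2] lists as open both the general problem and a rigorous treatment of even β.

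For the real Ginibre law [RS, PTZ], Rider and Sinclair noted the difficulty of finding a Painlevé formula. Baik and Bothner [BB] obtained (1) and a Hankel determinant formula. To my knowledge, no nonexistence theorem was known for any of these laws.

**Theorem 1.** *For $\beta>0$ the following are equivalent.*

- **(a)** *β is rational.*
- **(b)** *There is a constant $C$ such that, for every $x$, the function $w\mapsto F(x,w)$ satisfies a nontrivial homogeneous linear ODE of order at most $C$ with polynomial coefficients of degree at most $C$.*
- **(c)** *$F_\beta$ satisfies an ADE on $\mathbb R$.*
- **(d)** *$F_\beta$ satisfies an ADE on some half-line $(x_0,\infty)$.*

The ODE in (b) and the Bloemendal–Virág PDE form a Lax pair. The ADE in (c) is obtained as a determinant. I do not find its minimal order or identify it with Rumanov's system.

For the second result, let $\phi:\mathbb R\to\mathbb R$ be smooth, with all derivatives of order $\ge0$ decaying faster than any exponential. Let $H_t$ have kernel $\phi(x+y+t)$ on $L^2(\mathbb R_+)$, and put
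$$G(t)=\det(1-H_t),\qquad r(z)=\int\phi(y)e^{-izy}dy,\qquad \sigma(z)=1-r(z)r(-z).$$
The real Ginibre law is $G$ for $\phi(y)=\pi^{-1/2}e^{-y^2}$ [BB].

**Theorem 2.** *Suppose that $\sigma>0$ on $\mathbb R\setminus\{0\}$, and that either $\sigma(0)>0$, or $r(0)=1$ and $\sigma''(0)\ne0$. If $G$ satisfies an ADE near $-\infty$, then the complex zeros of σ generate a finitely generated additive group.*

*In particular, neither the real Ginibre law nor its function $p$ in (1) satisfies an ADE on any interval.*

Section 3 proves (a)⇒(b)⇒(c). The implication (c)⇒(d) is trivial. Sections 4 and 5 prove (d)⇒(a), and Section 6 proves Theorem 2.

## 2. Preliminaries

Throughout,
$$\nu=\beta/2,\qquad q=e^{2\pi i\nu},\qquad a=x^{1/2},\qquad S=\tfrac23x^{3/2},$$
$$\mathcal L_m=\partial_x+\nu^{-1}\partial_w^2+(x-w^2)\partial_w+mw .$$

### The diffusion

Let $b$ be a Brownian motion and consider, for $y\ge0$,
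$$d\psi=\psi'\,dy,\qquad d\psi'=\psi\big((x+y)\,dy+\sqrt{2/\nu}\,db_y\big).\tag{2}$$
Put $w_y=\psi'/\psi$ and let $\mathcal N$ count the zeros of ψ in $y>0$. Write $\mathbb P_{x,w}$ for the law with $w_0=w\in(-\infty,\infty]$.

By [RRV, Theorems 1.2 and 1.3] and [BV, Theorem 1.7], we have $F(x,w)=\mathbb P_{x,w}(\mathcal N=0)$. Almost surely $\mathcal N<\infty$ and $w_y\sim\sqrt y$. Also $1-F_\beta(x)=e^{-\beta S+o(S)}$ as $x\to+\infty$. The strong Markov property then gives
$$\mathbb P_{x,\infty}(\mathcal N\ge j)\le(1-F_\beta(x))^j=e^{-j\beta S+o(S)}.\tag{3}$$

Write $(\psi',\psi)=\varrho(\cos\theta,\sin\theta)$ with θ continuous, so that $w=\cot\theta$. Then θ is a diffusion with smooth coefficients which crosses $\pi\mathbb Z$ only upwards.

**Lemma 3.** *For bounded $f:\mathbb Z\to\mathbb C$, the function $u(x,\theta)=\mathbb E_{x,\theta}f(\lim_y\lfloor\theta_y/\pi\rfloor)$ is smooth on $\mathbb R^2$ and solves $\mathcal L_0u=0$. Moreover $\partial_x^ku(x,0)=O(x^{10k})$ as $x\to+\infty$.*

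*Proof.* The operator $\mathcal L_0$ is parabolic at finite $w$. In the coordinate $s=1/w$ it equals $Y_0+\nu^{-1}Y_1^2$, where
$$Y_0=\partial_x+(1-xs^2)\partial_s,\qquad Y_1=s^2\partial_s .$$
The fields $Y_0$ and $[Y_0,[Y_0,Y_1]]$ span at $s=0$. By Hörmander's theorem [H], all derivatives of a solution are locally bounded in terms of its supremum. Bounded pointwise limits of smooth solutions are therefore smooth solutions.

Now $u(x,\theta)=\mathbb E\,u(X,\theta_{X-x})$ for $X>x$. Such expectations are smooth solutions when the terminal data are smooth. A monotone class argument extends this to bounded Borel data.

For the bound near $x_0$, put $\delta=x_0^{-4}$, $s=\delta\rho$ and $x=x_0+\delta\rho+\delta^{5/2}\xi$. As $x_0\to\infty$, we have $\delta Y_0\to\partial_\rho$ and $\delta^{1/2}Y_1\to-\rho^2\partial_\xi$ in $C^\infty$ on compact sets. The limits satisfy the bracket condition. The constants in Hörmander's estimates depend only on bounds for derivatives of the coefficients and a lower bound in that condition, so they are uniform in $x_0$. Finally, $\partial_x=x_0^{10}\partial_\xi$. ∎

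### Two classical tools

We use the following consequence of the integrability of $\log|g|$ against harmonic measure.

**(U)** Let $g$ be bounded and analytic in a half-plane, possibly with a half-disc removed, and continuous up to the boundary. If $g$ decays exponentially along a boundary ray, then $g=0$.

We also use two differential rings of formal series. Their terms have degrees in $\mathbb R^2$, ordered lexicographically.

- **(A)** Terms $h(y)e^{-\lambda y}$ with $h\in\mathbb C[y]$, of degree $(\operatorname{Re}\lambda,\operatorname{Im}\lambda)$.
- **(B)** For irrational β, terms $e^{-j\beta S}a^{-3\nu l}h$ with $h\in\mathbb C((1/a))$ and $j,l\in\mathbb Z$, of degree $(j,l)$.

In each series, only finitely many terms have first coordinate of the degree below any given bound. The next argument is Ostrowski's [O].

**Lemma 4.** *In either ring, let $u=\sum_{k\ge0}u_k$ have nonzero terms of degrees $\gamma_0<\gamma_1<\cdots$. If $u$ satisfies an ADE, there is a δ such that, for all large $k$, $\gamma_k+\delta$ is a sum of degrees $\gamma_i$ with $i<k$, repetitions allowed.*

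*Proof.* Choose the equation $P$ of minimal total degree in $u,u',\dots$. Its linearization at $u$ is then a nonzero differential operator. Let Λ be the part of this operator of lowest degree δ. Terms of distinct degrees have nonzero Wronskian, so Λ kills only finitely many $u_k$. For large $k$, Taylor's formula gives
$$P(u_0+\dots+u_{k-1})=-\Lambda u_k+\text{terms of higher degree}.$$
Thus $\gamma_k+\delta$ occurs as a degree on the left. ∎

## 3. Rational β

Choose an integer $d\ge1$ with $q^d=1$. We construct a Riemann–Hilbert problem of size $2d$. It generalizes the Fokas–Its–Kitaev problem [FIK] for $\beta=2$. Its truncation at a root of unity resembles that of Coulomb gas integrals [FW].

### 3.1 The Riemann–Hilbert problem

Fix $N>d$ and $X>0$, and let $\omega(\lambda)=\lambda^{\nu-1}e^{-\lambda}$. Write $\int_{N,k}$ for integration against
$$\prod_{i<l}(\lambda_l-\lambda_i)^{2\nu}\prod_i\omega(\lambda_i)\,d\lambda_i$$
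over those $0<\lambda_1<\dots<\lambda_N$ with exactly $k$ points above $X$. For $z\notin\mathbb R$, using principal branches, define
$$\Psi_k(z)=\int_{N,k}\prod_i(z-\lambda_i)^{-\nu},$$
$$R_k(z)=\int_0^\infty\frac{h^{-\nu}}{\Gamma(1-\nu)}\,\omega(z+h)\int_{N-1,k}\prod_i\frac{(z+h-\lambda_i)^{2\nu}}{(z-\lambda_i)^{\nu}}\;dh .$$
Here $h_+^{-\nu}/\Gamma(1-\nu)$ means the distribution $\partial_h^l\,h_+^{l-\nu}/\Gamma(1+l-\nu)$ for any integer $l\ge\operatorname{Re}\nu$. It is entire in ν.

**Growth.** Put $\Delta=1+|\operatorname{Im}z|^{-1}$. We claim that
$$|\Psi_k|\le C_{N,X}(1+|z|)^{-\nu N}\Delta^{C},\qquad |e^{z}R_k|\le C_{N,X}(1+|z|)^{\nu N}\Delta^{C},\tag{4}$$
where the exponent $C$ is independent of $N$ and $X$. Indeed,
$$\frac{1+|z|}{|z-\lambda|}\le(1+\lambda)\Big(1+\frac1{|z-\lambda|}\Big).$$
If $\lambda_l$ is the point nearest to $z$, then $|z-\lambda_i|\ge|\lambda_i-\lambda_l|/2$. The Vandermonde factor therefore absorbs all singular factors but one. This proves the first bound.

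The same argument bounds the function of $h$ that is paired with $h_+^{-\nu}/\Gamma(1-\nu)$ by
$$C_{N,X}|e^{-z}|e^{-h/2}(1+|z|)^{\nu N}\Delta^{\nu+1}.$$
By Cauchy's estimates each $h$-derivative costs one factor Δ, which proves the second bound. Each $z$-derivative in (4) likewise costs one factor Δ.

Similar bounds hold locally uniformly in $\operatorname{Re}\nu>0$. Hence the boundary values $\Psi_k^\pm,R_k^\pm$ on $\mathbb R$ exist as distributions and are analytic in ν.

**Jumps.** Put $c=2\pi i/\Gamma(\nu)$, $R_{-1}=0$, and
$$A_k^+=cR_k^+-(q^{k+1}-1)\Psi_{k+1}^+-\Psi_k^-+q^k\Psi_k^+,$$
$$A_k^-=cR_k^--(1-q^{-k-1})\Psi_{k+1}^--q^{-k}\Psi_k^-+\Psi_k^+ .$$

**Lemma 5.** *For every $\nu>0$ and $0\le k<N$,*
$$\begin{aligned}
&\Psi_k^-=\Psi_k^++cR_{k-1}^+,\quad R_k^-=R_k^+ &&\text{on }(X,\infty),\\
&A_k^+=A_k^-=0 &&\text{on }(0,X),\\
&\Psi_k^-=q^N\Psi_k^+,\quad A_k^-=q^{-N}A_k^+ &&\text{on }(-\infty,0).
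\end{aligned}$$

*Proof.* By analyticity in ν we may assume $0<\nu<1$. The boundary values are then given by absolutely convergent integrals. Put $t=e^{i\pi\nu}$ and $[j]=(t^j-t^{-j})/(t-t^{-1})$. Let $I_{k,j}$ be the part of $\int_{N,k}\prod|z-\lambda_i|^{-\nu}$ in which exactly $j$ points exceed $z$. Then
$$\Psi_k^\pm=\sum_jt^{\mp j}I_{k,j}.$$

In $R_k$, regard $u=z+h$ as an $N$th point. Suppose that $u>0$, that $j$ of the $N$ points exceed $z$, and that $l$ of them exceed $u$. The phase of the integrand is then $t^{\pm(2l-j+1)}$.

For $z>X$, summing over $0\le l<j$ gives $\Gamma(1-\nu)R_k^\pm=\sum_j[j]I_{k+1,j}$.

For $0<z<X$, the case $u>X$ corresponds to $0\le l\le k$, and the case $u<X$ to $k\le l<j$. Summing gives
$$\Gamma(1-\nu)R_k^\pm=t^{\pm(k+1)}[k+1]\Psi_{k+1}^\pm+t^{\pm k}\sum_j[j-k]I_{k,j}.$$

For $z<0$, only $j=N$ occurs. The last formula acquires one more term, from $z<u<0$. That term is $-t^{\pm N}$ times an integral which does not depend on the sign.

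Multiplying these formulas by $t-t^{-1}=c/\Gamma(1-\nu)$ proves the lemma. ∎

Since $q^d=1$, the function $\Psi_d$ drops out of $A_{d-1}^\pm$. Consequently the row vector
$$Y=(\Psi_0,\dots,\Psi_{d-1},R_0,\dots,R_{d-1})$$
satisfies $Y^-=Y^+\mathsf M$ on each of the three intervals, with a constant $2d\times2d$ matrix $\mathsf M$. This is the only place where rationality is used.

### 3.2 A linear ODE of bounded size

**Lemma 6.** *For $X$ outside a discrete subset of $(0,\infty)$, the function $\Psi_0$ satisfies a nontrivial linear ODE of order $2d$. Its coefficients are polynomials whose degrees are bounded independently of $N$ and $X$.*

*Proof.* We first show that the components of $Y$ are linearly independent. As $X\to\infty$, under the normalized measure $\int_{N,k}$ the $k$ largest points are $X+O(1)$ and the others are $O(1)$, with exponential tails. So for $\operatorname{Im}\zeta>0$, after division by constants,
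$$\Psi_k(X\zeta)\to\zeta^{-\nu N}(1-1/\zeta)^{-\nu k},\qquad e^{X\zeta}R_k(X\zeta)\to\zeta^{\nu N-1}(1-1/\zeta)^{\nu k}.$$
For large $X$ the $\Psi_k$ are therefore independent, and so are the $R_k$. A function in both spans vanishes, by (4) and (U) applied in $\operatorname{Im}z\ge1$.

Rescaling the integration variables by $X$ shows that the Wronskian of $Y$ at $z=X\zeta$ is real analytic in $X>0$. Independence thus holds outside a discrete set of $X$. By conjugation it holds in both half-planes. In particular the matrices $\mathsf M$ are invertible, and $Y$ continues analytically across each interval.

Let $D_i$ be the minor of the matrix with rows $Y,Y',\dots,Y^{(2d)}$ obtained by deleting $Y^{(i)}$. Then
$$\sum_i(-1)^iD_i\Psi_0^{(i)}=0,\qquad D_{2d}\not\equiv0 .$$
Continuation around $0$ or $X$ multiplies all the $D_i$ by a common nonzero constant. Choose $\alpha,\alpha'$ with real parts in $[0,1)$ such that
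$$g_i=e^{dz}z^\alpha(z-X)^{\alpha'}D_i$$
is single valued on $\mathbb C\setminus\{0,X\}$.

The powers $\pm\nu N$ in (4) cancel in each minor. Hence $|g_i|\le C_{N,X}(1+|z|)^2\Delta^{C'}$ with $C'$ independent of $N$ and $X$. Average the subharmonic function $\log|g_i|$ over discs of radius $\frac12\min(1,|z|,|z-X|)$. This shows that $g_i$ has poles of order at most $C'$ at $0$ and $X$, and is $O(z^2)$ at infinity. So $g_i$ is rational of bounded degree. ∎

### 3.3 Proof of (a)⇒(b)

Let $B$ be lower bidiagonal with independent entries: diagonal $\sqrt\ell\,\chi_{\beta N},\chi_{\beta(N-1)},\dots,\chi_\beta$ and subdiagonal $\chi_{\beta(N-1)},\dots,\chi_\beta$. Let $\mathbb P_\ell$ be the law of $J=\frac12BB^T$. We use two known results.

1. By [DE], for $\ell=1$ the eigenvalues of $J$ have the density of §3.1, up to normalization. The squared first components $p_i$ of the eigenvectors are Dirichlet$(\nu,\dots,\nu)$ and independent of the eigenvalues.
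2. By [BV, Theorem 1.1], if $m=(N/4)^{1/3}$, $m(2-\ell_N)\to w$ and $m^2(X_N/(\nu N)-4)\to x$, then $\mathbb P_{\ell_N}(\lambda_{\max}\le X_N)\to F(x,w)$.

We have $J_{11}=\sum p_i\lambda_i$, and Dirichlet's integral gives $\mathbb E_p(z-J_{11})^{-\nu N}=\prod(z-\lambda_i)^{-\nu}$. Therefore, for $\operatorname{Re}z>X$, $\Psi_0$ is a constant multiple of the Laplace transform of
$$f(s)=s^{\nu N-1}\,\mathbb E_1\big[e^{sJ_{11}};\ \lambda_{\max}\le X\big].$$
Exponential tilting of the Gamma$(\nu N)$ variable $J_{11}$ shows that, for $0<s<1$,
$$f(s)=s^{\nu N-1}(1-s)^{-\nu N}\,\mathbb P_{1/(1-s)}(\lambda_{\max}\le X).$$

Under the Laplace transform, Lemma 6 gives a nontrivial linear ODE for $f$ of bounded order and degree. The prefactor $s^{\nu N-1}(1-s)^{-\nu N}$ has a rational logarithmic derivative of bounded degree. So the probability on the right also satisfies such an ODE.

Put $s=\frac12-\frac{w}{4m}$, and choose $X_N$ as in result 2, avoiding the exceptional sets. Write the ODE in the variable $w$, normalize its coefficient vector to have length one, and pass to a convergent subsequence. By bounded convergence, the nonzero limit operator kills $F(x,\cdot)$ as a distribution. Since $F$ is smooth, this proves (b).

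### 3.4 Proof of (b)⇒(c)

By Lemma 3, $F$ has a Taylor series $\sum a_k(x)w^{-k}$ at $w=+\infty$, with $a_0=F_\beta$. The equation $\mathcal L_0F=0$ reads
$$(k+1)a_{k+1}=-a_k'+(k-1)xa_{k-1}-\nu^{-1}(k-1)(k-2)a_{k-2},\tag{5}$$
with $a_{-1}=a_{-2}=0$. So $(a_0,\dots,a_r)$ and $(F_\beta,\dots,F_\beta^{(r)})$ are related by an invertible triangular matrix over $\mathbb C[x]$.

Apply the $n=(C+1)^2$ operators $w^i\partial_w^l$, $0\le i,l\le C$, to a general series $\sum a_kw^{-k}$. The coefficients of the results form an infinite matrix with $n$ columns, whose entries are linear in the $a_k$. Some $n\times n$ minor $Q(a_0,\dots,a_r)$ is a nonzero polynomial, because the lacunary series $\sum w^{-k!}$ satisfies no linear ODE with polynomial coefficients.

By (b), $Q(a_0(x),\dots,a_r(x))=0$ for every $x$. By (5), this is a nontrivial ADE for $F_\beta$. ∎

## 4. Analytic continuation of the counting statistics

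**Proposition 7.** *Let β be irrational and $j\ge1$. For large $|x|$, the function $\Theta_j(x)=\mathbb E_{x,\infty}\,q^{j\mathcal N}$ extends analytically to $0<\arg x<3\pi/4$, smoothly up to the positive axis. It and each of its derivatives are $O(e^{C|S|})$ for $0\le\arg x\le2\pi/3$. On the ray $\arg x=2\pi/3$ it has a termwise differentiable expansion*
$$\Theta_j(x)\sim e^{-j\beta S}a^{-3\nu j^2}\sum_{k\ge0}c_{jk}a^{-3k},\qquad c_{j0}\neq0.\tag{6}$$

The idea is to express $\Theta_j$ through a moment of the solution of (2), which makes sense for complex $x$. The intertwining operators below are modelled on the fractional-calculus symmetries of the quantum Painlevé equations [Na]. The normalization of ψ is close in spirit to the stochastic Airy function [LP].

Put
$$M=2\nu j,\qquad \mu=q^j=e^{i\pi M},\qquad \kappa=-\frac M2-\frac{M(M-1)}{2\nu}=-2\nu j^2-\nu j+j.$$
Let $\Sigma=\{|x|\ge x_0,\ 0\le\arg x\le3\pi/4\}$ with $x_0$ large. Let $\Sigma'$ be the part of Σ where $\arg x\ge7\pi/12$.

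### Step 1. Intertwining operators

Let $\mathcal E_m$ consist of the functions $\varrho^mg(\theta)$ with $g$ smooth and $g(\theta+\pi)=\mu g(\theta)$. Identify such a function with its restriction $f(w)$ to $\psi=1$, $0<\theta<\pi$, so that $f(\cot\theta)=g(\theta)/\sin^m\theta$. We use the norm
$$\sup|g|\asymp\sup|f(w)|(1+|w|)^{-m}.$$
On these functions the backward operator of (2) is $\mathcal L_m$.

For $m\ge0$ define $\mathcal K_m:\mathcal E_{-m-2}\to\mathcal E_m$ by
$$g\mapsto\int_0^\pi\sin^m\!\alpha\;g(\theta+\alpha)\,d\alpha .$$
Equivalently,
$$\mathcal K_mf(w)=\int_{-\infty}^w(w-v)^mf(v)\,dv+\mu\int_w^\infty(v-w)^mf(v)\,dv .$$
This is the standard intertwiner for the universal cover of $SL_2(\mathbb R)$. Its value at a vector ξ is the integral of $\det(\xi,\xi')^mf(\xi')\det(\xi',d\xi')$ over the half-turn starting at the ray of ξ. It therefore commutes with the vector fields $\psi'\partial_\psi$ and $\psi\partial_{\psi'}$, and so $\mathcal L_m\mathcal K_m=\mathcal K_m\mathcal L_{-m-2}$.

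Next put $V(w)=\nu(w^3/3-xw)$ and
$$\mathcal T_mf(w)=\int_w^\infty(v-w)^{m+\nu}e^{V(w)-V(v)}f(v)\,dv .$$
We have
$$V(w+h)-V(w)=\nu h(w^2+wh+h^2/3-x),\qquad w^2+wh+h^2/3\ge(w^2+h^2)/16.\tag{7}$$
Substitute $v=w+u/w^2$ and $s=1/w$. The exponent becomes $-\nu u(1-xs^2+us^3+u^2s^6/3)$, and the region $u>s^{-2}$ is negligible with all derivatives. This shows that $\mathcal T_m$ maps $\mathcal E_{m+2\nu}$ to $\mathcal E_{-m-2}$, smoothly in $x$. By (7) its norm is $O(e^{C|x|^{3/2}})$ for complex $x$, and $O(1)$ for $\operatorname{Re}x\le0$.

We claim that $\mathcal L_{-m-2}\mathcal T_m=\mathcal T_m\mathcal L_{m+2\nu}$. Write the kernel as $e^{V(w)-V(v)}k$, where $k=(v-w)_+^{m+\nu}$. Apply $\mathcal L_{-m-2}$ in $(x,w)$, and separately apply the transpose of the spatial part of $\mathcal L_{m+2\nu}$ in $v$. After removing the exponential, the two results are
$$\nu^{-1}k_{ww}+(w^2-x)k_w+(\nu(v-w)-mw)k$$
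and
$$\nu^{-1}k_{vv}-(v^2-x)k_v+(m+2\nu)vk .$$
They agree as distributions, because $k_w=-k_v$ and $(v-w)k_v=(m+\nu)k$. This proves the claim.

Now define
$$\mathcal J_x=(\mathcal K_0\mathcal T_0)(\mathcal K_{2\nu}\mathcal T_{2\nu})\cdots(\mathcal K_{M-2\nu}\mathcal T_{M-2\nu}):\mathcal E_M\to\mathcal E_0 .$$
It maps solutions of $\mathcal L_Mu=0$ to solutions of $\mathcal L_0u=0$. For real $x<X$, let $P_{x,X}f$ be the expectation of $f$ at time $X-x$ under (2). The backward equation and Itô's formula give
$$\mathcal J_xP_{x,X}=P_{x,X}\mathcal J_X.\tag{8}$$
By density, (8) also holds when $g$ is merely continuous.

### Step 2. A formula for $\Theta_j$ on the real axis

Let $f_x(w)=e^{-MS}a^\kappa(w+a)^M$, with $\arg(w+a)\in[0,\pi]$. We claim that $\mathcal J_xf_x$ is bounded uniformly in large real $x$, and that
$$(\mathcal J_xf_x)(a\xi)\to c_j>0\qquad\text{as }(x,\xi)\to(\infty,1).\tag{9}$$

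After scaling all variables by $a$, the operator $\mathcal K_m\mathcal T_m$ is $a^{2m+\nu+2}$ times a double integral over $\xi_1<\xi_2$. Its exponential factor is
$$\exp\Big(\nu a^3\int_{\xi_1}^{\xi_2}(1-v^2)\,dv\Big).$$
The exponent has a unique nondegenerate maximum $\beta S$, at $(\xi_1,\xi_2)=(-1,1)$. By Laplace's method, $e^{-\beta S}a^{1-2m-\nu}\mathcal K_m\mathcal T_m$ preserves the following property of a family of functions of ξ: it is bounded in norm and has a positive limit as $(x,\xi)\to(\infty,1)$.

In the product of the $j$ factors, the exponentials cancel $e^{-MS}$. The total power of $a$ is
$$\kappa+M+\sum_{i=0}^{j-1}(4\nu i+\nu-1)=0.$$
This proves the claim.

Put $W_x^L=P_{x,x+L}f_{x+L}$ and $\Theta^L(x)=(\mathcal J_xW_x^L)(+\infty)$. Let $\mathcal N_L$ count the zeros of ψ in $(0,L]$. By (8), (9) and $w_L\sim\sqrt L$,
$$\Theta^L(x)=\mathbb E_{x,\infty}\big[\mu^{\mathcal N_L}(\mathcal J_{x+L}f_{x+L})(w_L)\big]\longrightarrow c_j\Theta_j(x)\qquad(L\to\infty).\tag{10}$$

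### Step 3. Complex $x$

Let $x\in\Sigma$, $\psi(0)=1$ and $\psi'(0)=w\in\mathbb R$. When discussing the process, we evaluate $a$ and $S$ at the running point $x+y$. Note that $\operatorname{Re}a\ge|a|/3$ and $|x+y|\asymp|x|+y$. Put $\alpha_\pm=\psi'\pm a\psi$.

If $\operatorname{Im}x>0$, then $\operatorname{Im}(\psi'\bar\psi)=\operatorname{Im}x\int_0^y|\psi|^2>0$. So $w_y$ lies in the upper half-plane for $y>0$, neither ψ nor $\alpha_+$ vanishes, and $\arg\psi$ increases. As $\operatorname{Im}x\downarrow0$, $\arg\psi$ gains π at each real zero. Hence
$$W_x^L(w)=\mathbb E\big[e^{-MS}a^\kappa\alpha_+^M\big]_{y=L},$$
with the branch chosen continuously in $y$, extends $W^L_x$ continuously to Σ and analytically to its interior.

We need a bound that is uniform in $L$. Equation (2) becomes
$$d\alpha_\pm=\pm a\alpha_\pm\,dy+\frac{\alpha_+-\alpha_-}{2a}\Big(\sqrt{2/\nu}\,db\pm\frac{dy}{2a}\Big).$$
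Put $A=(\alpha_+,|a|^{-1/2}\alpha_-)$, $\chi=|A_2|/|A|$ and $\varepsilon=|a|^{1/2}\chi+|a|^{-1/2}$. Then
$$dA=\operatorname{diag}(a,-a)A\,dy+\big(A+O(\varepsilon|A|)\big)\frac{\sqrt{2/\nu}\,db}{2a}+\big(A+O(\varepsilon|A|)\big)\frac{dy}{4a^2}.$$
Let $\Omega=|e^{-MS}|\,|a|^\kappa|A|^M$. By Itô's formula and the choice of κ, the drift of Ω divided by Ω equals
$$-2M\chi^2\operatorname{Re}a+\frac{M^2}{4\nu}\big(\operatorname{Im}a^{-1}\big)^2+O\big((\varepsilon+\varepsilon^2)|a|^{-2}\big).$$
The error term is $O(\chi^2+|a|^{-5/2})$. So the whole expression is at most
$$C|x+y|^{-5/4}+C(\operatorname{Im}x)^2|x+y|^{-3},$$
whose integral over $y\ge0$ is bounded uniformly on Σ. Therefore
$$\mathbb E[\Omega_{\tau'}\mid\mathcal F_\tau]\le C\,\Omega_\tau\quad\text{for bounded stopping times }\tau\le\tau'.\tag{11}$$

It follows that $|\Theta^L|\le e^{C|S|}$ on Σ, uniformly in $L$. Take a subsequential limit by Montel's theorem. Apply Cauchy's formula on unit half-discs centred on the real axis, and use (10) and dominated convergence. The limit then has boundary values $c_j\Theta_j$. These are smooth with polynomially bounded derivatives, by Lemma 3. The standard estimates for Cauchy integrals of smooth functions now give smoothness up to the axis and the asserted derivative bounds.

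### Step 4. Expansion of $W^L_x$ in $\Sigma'$

Put $\zeta=2a/(w+a)$. For a polynomial $U$, direct calculation gives
$$\mathcal L_M\big[f_x\,a^{-3k}U(\zeta)\big]=f_x\,a^{-3k}\Big[2a(1-\zeta)U'+\frac{(2\kappa-6k+\mathcal B)U}{4a^2}\Big],$$
where
$$\mathcal B\zeta^l=2l\zeta^l+(M-l)\zeta^{l+1}+\nu^{-1}(M-l)(M-l-1)\zeta^{l+2}.$$
Define polynomials by $U_0=1$ and
$$8(1-\zeta)U_{k+1}'=-(2\kappa-6k+\mathcal B)U_k .$$
This requires the right side to vanish at $\zeta=1$. For $k=0$ it does, by the choice of κ. For $k\ge1$ the requirement uniquely fixes the constant of integration in $U_k$.

Set $\widehat W^K_x=f_x\sum_{k\le K}a^{-3k}U_k(\zeta)$ with $K\ge1$. For bounded ζ, we have $\mathcal L_M\widehat W^K=O(|a|^{-3K-2}|f_x|)$.

Let $x\in\Sigma'$ and $\eta=\alpha_-/\alpha_+=1-\zeta$. For real $w$ we have $|\eta_0|<3$. Let τ be the first time at which $|\eta|=4$. Before τ,
$$d\eta=\big(-2a\eta+O(|a|^{-2})\big)dy+O(|a|^{-1})\,db,$$
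and the martingale coefficient of Ω is $O(\Omega/|a|)$.

Consider $H=\Omega\exp(|a|(|\eta|^2-16))$. Its drift is at most $(C-4|a|\,|\eta|^2\operatorname{Re}a)H$. This is negative when $|\eta|\ge1$, and at most $Ce^{-15|a|}\Omega$ otherwise. Also $H_0\le e^{-7|x|^{1/2}}\Omega_0$ and $H_\tau=\Omega_\tau$. Using (11), we obtain for every $K$
$$\mathbb E[\Omega_\tau;\tau\le L]\le C_K|x|^{-3K/2}\,\Omega_0 .$$

Now apply Itô's formula to $\psi^M\widehat W^K$ up to time $\tau\wedge L$. There are three error terms.

- By (11), the drift contributes $O(|x|^{-3K/2}\Omega_0)$.
- On $\{\tau\le L\}$, both the stopped value and the contribution to $W_x^L$ are $O(|x|^{-3K/2}\Omega_0)$ in expectation, by the last display and (11).
- On $\{\tau>L\}$, the terminal values differ by $O(L^{-3/2}\Omega_L)$.

Altogether,
$$|W_x^L(w)-\widehat W^K_x(w)|\le C_K\big(|x|^{-3K/2}+L^{-3/2}\big)\Omega_0 .\tag{12}$$
Since $\mathcal J_x$ has bounded norm on $\Sigma'$, it remains to expand $\mathcal J_x\widehat W^K_x$.

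### Step 5. The expansion (6)

Say that $f(w,a)\in\mathcal E_m$ has degree δ if it is analytic in $a$ for $\pi/4<\arg a<3\pi/4$ and $f(sw,sa)=s^\delta f(w,a)$ for $s>0$. The terms of $e^{MS}\widehat W^K$ have degrees $\kappa+M-3k$. The operator $\mathcal K_m$ raises degrees by $m+1$.

In $\Sigma'$, (7) shows that $\mathcal T_m$ is governed by the endpoint $v=w$. Watson's lemma, applied uniformly in $w$, expands $\mathcal T_mf$ in terms of degrees $\delta-2(m+\nu+1)-3k$. The remainder in norm is smaller than any prescribed power of $|a|$ once enough terms are taken. The leading term is
$$\Gamma(m+\nu+1)\big(\nu(w^2-a^2)\big)^{-m-\nu-1}f .$$
The leading degree after applying $\mathcal J_x$ is therefore
$$\kappa+M-\sum_{i=0}^{j-1}(2\nu i+2\nu+1)=-3\nu j^2 .$$
An element of $\mathcal E_0$ of degree δ takes the value $\mathrm{const}\cdot a^\delta$ at $w=+\infty$. With (12), this gives (6) uniformly in $\Sigma'$. Cauchy's estimates allow termwise differentiation on the ray $\arg x=2\pi/3$.

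To see that $c_{j0}\ne0$, evaluate the leading term at $a=i$. The function $(w+i)^M$ corresponds to $g(\theta)=e^{iM\theta}$. The leading part of each $\mathcal T_m$ multiplies $g$ by a positive constant. Each $\mathcal K_m$ multiplies it by
$$\int_0^\pi\sin^m\!\alpha\;e^{iM\alpha}d\alpha=\frac{\pi e^{i\pi M/2}\,\Gamma(m+1)}{2^m\,\Gamma(1+\frac{m+M}2)\,\Gamma(1+\frac{m-M}2)} .$$
This is nonzero, because $(m-M)/2$ is a nonzero integer multiple of the irrational number ν. ∎

As a check, for $j=1$ these formulas give $c_{10}=(q-1)\Gamma(\nu)/(2\pi(8\nu)^\nu)$. This agrees with the right-tail constant of $F_\beta$ computed by Borot and Nadal [BN].

## 5. Irrational β: proof of (d)⇒(a)

Suppose that β is irrational and that $F_\beta$ satisfies an ADE $P(F_\beta)=0$ for large $x$. Put $Z_0=1$ and
$$Z_j(x)=\mathbb E_{x,\infty}\prod_{i=0}^{j-1}\frac{q^{\mathcal N}-q^i}{1-q^{i+1}} .$$
The sum of these telescopes:
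$$\sum_{j\le k}Z_j=\mathbb E_{x,\infty}\prod_{i=1}^k\frac{q^{\mathcal N}-q^i}{1-q^i}.$$
Thus $Z_j$ and $F_\beta-\sum_{i<j}Z_i$ are expectations of bounded functions of $\mathcal N$ that vanish for $\mathcal N<j$. By (3), as $x\to+\infty$,
$$|Z_j|+\Big|F_\beta-\sum_{i<j}Z_i\Big|\le e^{-j\beta S+o(S)}.\tag{13}$$
Lemma 3 and the Landau–Kolmogorov inequalities on unit intervals give the same bound for each derivative.

On the other hand, $Z_j$ is a linear combination of $1,\Theta_1,\dots,\Theta_j$ in which $\Theta_j$ has a nonzero coefficient. On the ray $\arg x=2\pi/3$ we have $S<0$, so $\Theta_j$ exponentially dominates the others. The expansion $\widehat Z_j$ of $Z_j$ on this ray is therefore a nonzero term of degree $(j,j^2)$ in ring (B).

Let $P_k$ be the coefficient of $\epsilon^k$ in $P(\sum_j\epsilon^jZ_j)$. We show by induction that $P_k\equiv0$. If the earlier ones vanish, then (13) and $P(F_\beta)=0$ show that
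$$g=e^{k\beta S}P_k$$
decays exponentially in $S$ on the positive axis.

In the variable $S$, the sector $0\le\arg x\le2\pi/3$, $|x|$ large, is a half-plane with a half-disc removed. By Proposition 7, $g$ is of exponential type there and polynomially bounded on the negative axis. For large $C$, the function $S^{-C}e^{iCS}g$ is bounded on the real and imaginary axes. It is then bounded throughout, by the Phragmén–Lindelöf principle in each quadrant. By (U), $g=0$.

Now expand $P_k\equiv0$ on the ray. The sets of exponents $-3\nu l+\mathbb Z$ are disjoint for distinct $l$, because ν is irrational. So the terms of each degree $(k,l)$ vanish separately. This says that $\sum_j\widehat Z_j$ satisfies $P=0$ in ring (B).

By Lemma 4 there are $\delta_1,\delta_2$ such that, for every large $j$,
$$j+\delta_1=\sum_ij_i,\qquad j^2+\delta_2=\sum_ij_i^2,\qquad 0\le j_i\le j-1 .$$
By convexity, the first and third conditions force $\sum j_i^2\le(j-1)^2+(|\delta_1|+1)^2$. This contradicts the second for large $j$. Theorem 1 is proved. ∎

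## 6. Proof of Theorem 2

We expand $G$ at $-\infty$ to all exponential orders, going beyond the Akhiezer–Kac terms of [Bo]. The starting point is the classical equivalence of left and right inverse scattering (cf. [Dy]), which we derive for completeness.

**The left scattering data.** Let $\epsilon=1$ if $\sigma(0)=0$, and $\epsilon=0$ otherwise. For $\operatorname{Im}z>0$ put
$$T(z)=\Big(\frac z{z+i}\Big)^{\epsilon}\exp\Big(\frac1{2\pi i}\int_{\mathbb R}\frac{\log[\sigma(s)(1+s^{-2})^\epsilon]}{s-z}\,ds\Big).$$
This function has no zeros in the upper half-plane and continues analytically across $\mathbb R$. On $\mathbb R$ it satisfies $T(z)T(-z)=\sigma(z)$ and $T=1+T_1/z+o(1/z)$. Define
$$\tilde r(z)=-r(-z)\frac{T(z)}{T(-z)}=-\frac{r(-z)T(z)^2}{\sigma(z)} .$$
It is analytic near $\mathbb R$, and $|\tilde r|=|r|$ on $\mathbb R$. Its poles in the upper half-plane are exactly the zeros of σ there, since $r(-z)\ne0$ at such a zero.

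Let $\tilde\phi$, $\tilde H_t$ and $\tilde G$ correspond to $\tilde r$. The operators $H_t$ and $\tilde H_t$ are compact and $|r|<1$ almost everywhere, so both have norm less than one. We claim that
$$G(t)=Ce^{ct}\,\tilde G(-t)\tag{14}$$
for some constants $C\ne0$ and $c$.

Let $B=(1-H_t)^{-1}\phi(\cdot+t)$. Dyson's formula [Dy] states that $B(0)=2(\log G)'(t)$. Put $m(z)=1+\int_0^\infty B(y)e^{izy}dy$, and let $\mathcal H^2$ be the Hardy space of the upper half-plane. The equation for $B$ says that $m$ is the unique element of $1+\mathcal H^2$ for which
$$g(z):=m(-z)-r(z)e^{izt}m(z)\in1+\mathcal H^2 .$$
If $\epsilon=1$, then $g(0)=0$. So in both cases $\tilde m=g/T$ lies in $1+\mathcal H^2$. Direct substitution gives
$$\tilde m(-z)-\tilde r(z)e^{-izt}\tilde m(z)=T(z)m(z)\in1+\mathcal H^2 .$$
Thus $\tilde m$ is the corresponding function for $\tilde r$ and $-t$. Comparing coefficients of $1/z$ in $g=T\tilde m$ gives $B(0)+\tilde B(0)=iT_1$. This integrates to (14).

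**The expansion.** In each strip $0\le\operatorname{Im}z\le C$, the function $\tilde r$ has finitely many poles and decays rapidly. Shifting the contour gives, as $y\to+\infty$, the termwise differentiable expansion
$$\tilde\phi(y)\sim\sum_{\lambda\in E}h_\lambda(y)e^{-\lambda y},\qquad E=\{-iz:\ \sigma(z)=0,\ \operatorname{Im}z>0\},$$
with nonzero polynomials $h_\lambda$. Substitute it into
$$\log\tilde G(y)=-\sum_{k\ge1}\frac1k\int_{\mathbb R_+^k}\prod_{i=1}^k\tilde\phi(y+x_i+x_{i+1})\,dx,\qquad x_{k+1}=x_1 .\tag{15}$$
The $k$th term has an expansion in ring (A) whose exponents are sums of $k$ elements of $E$. Every element of $E$ occurs in the term $k=1$. The terms with $k>K$, and their derivatives, contribute $O(e^{-c'Ky})$ for a fixed $c'>0$. So by (14), $G(-y)$ has a termwise differentiable expansion in ring (A).

**The obstruction.** Suppose that $G$ satisfies an ADE near $-\infty$. Then so does this formal expansion. By Lemma 4, its exponents generate a finitely generated group Γ. By (14), Γ contains the exponents of $\tilde G$, and hence those of $\log\tilde G$.

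If $E\not\subset\Gamma$, choose $\lambda\in E\setminus\Gamma$ with minimal real part. It is not a sum of two or more elements of $E$, since these would have smaller real parts and so lie in Γ. Its contribution to the term $k=1$ of (15) therefore cannot cancel. This gives $\lambda\in\Gamma$, a contradiction. Hence $E\subset\Gamma$. Since σ is even, the first assertion follows.

**The real Ginibre law.** Here $r(z)=e^{-z^2/4}$ and $\sigma(z)=1-e^{-z^2/2}$, so the hypotheses hold. The zeros of σ include $\sqrt{4\pi i}\,\sqrt\ell$ for every prime $\ell$, and these numbers are linearly independent over $\mathbb Q$. So $G$ satisfies no ADE near $-\infty$. Being entire, it satisfies none on any interval.

Finally, (1) gives $2(\log G)''=p'-p^2$. An ADE for the real analytic function $p$ would therefore give one for $G$. ∎
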